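\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mm}[1]{\mathrm{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\MinVol}{\operatorname{MinVol}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title{Minimal volume for exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every homotopy sphere of odd dimension admits a polarized $T$-structure, and hence has zero minimal volume. More generally, for a simply connected closed manifold of odd dimension at least $9$, we give a sufficient condition in complex bordism for the minimal volume to vanish. As an application, it vanishes for every such manifold that is tangentially homotopy equivalent to a manifold with torsion-free homology and a free circle action.
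\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Deciding which manifolds collapse with bounded curvature is a basic problem between Riemannian geometry and topology. Gromov \cite{G} defined the \emph{minimal volume} of a closed smooth manifold by
$$\MinVol(M)=\inf\{\mm{Vol}(M,g): |\mm{sec}_g|\le 1\}.$$
It is positive if the Euler characteristic, a Pontryagin number or the simplicial volume is nonzero. It vanishes if $M$ has a circle action without fixed points. Cheeger and Gromov \cite{CG} showed that a compatible system of local actions, called a polarized $F$-structure, is enough. The invariant is sensitive to the smooth structure: Bessi\`eres \cite{Be} found homeomorphic manifolds with different minimal volumes, and Kotschick \cite{Ko} showed that in dimension $4$ even its vanishing depends on the smooth structure.

For a simply connected manifold of odd dimension, the three obstructions above are zero, and it is an open question whether the minimal volume always vanishes. Paternain and Petean \cite{PP} proved that it does for a large class of simply connected $5$-manifolds.

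The first test case is that of homotopy spheres. Those that bound parallelizable manifolds are links of Brieskorn singularities \cite{Br}, so they have circle actions without fixed points. Free circle actions have recently been found on some infinite families of the other homotopy spheres \cite{BB,BQ}. However, it is unknown whether every homotopy sphere has a nontrivial smooth circle action at all (see \cite{Sch}), and to our knowledge the vanishing of the minimal volume has remained open in general. Our main theorem settles it.

\begin{theorem}\label{main}
Let $\Sigma$ be a smooth homotopy sphere of dimension $n\ge 1$.
\begin{enumerate}
\item If $n$ is odd, then $\Sigma$ admits a polarized $T$-structure.
\item $\MinVol(\Sigma)=0$ if and only if $n$ is odd.
\end{enumerate}
\end{theorem}

Polarized $T$-structures are recalled in Definition \ref{defT}. Theorem \ref{main} includes the homotopy spheres of dimension $8j+1$ that bound no spin manifold, which carry no metric of positive scalar curvature \cite{Hi}.

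The theorem follows from a bordism criterion. Let $\xi$ be a stable vector bundle over a space $X$, with Thom spectrum $\mm{M}\xi$. A \emph{normal map} from $M$ to $(X,\xi)$ is a map $f:M\to X$ with a stable isomorphism $\nu_M\cong f^\ast\xi$, where $\nu_M$ is the stable normal bundle. For closed $M$ of dimension $n$, it defines a class $[M]\in\pi_n(\mm{M}\xi)$. All stable bundles have virtual rank $0$.

\begin{theorem}\label{criterion}
Let $n=2k+1\ge 9$, and let $\xi$ be a stable vector bundle over a simply connected CW complex $X$ of finite type. Let $M$, $M_0$ be closed smooth $n$-manifolds with normal maps to $(X,\xi)$. Assume that
\begin{enumerate}
\item the map $M\to X$ is $k$-connected;
\item $M_0$ is empty or has a free smooth circle action;
\item $[M]$ and $[M_0]$ have the same image in $\mm{MU}_n(\mm{M}\xi)$.
\end{enumerate}
Then $M$ admits a polarized $T$-structure, and $\MinVol(M)=0$.
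\end{theorem}

The normal map of $M_0$ need not be invariant under the action. Here are two further consequences. A homotopy equivalence is called \emph{tangential} if it preserves the stable tangent bundle.

\begin{theorem}\label{appl}
Let $M$ be a simply connected, closed, smooth manifold of odd dimension at least $9$. Then $\MinVol(M)=0$ in each of the following cases.
\begin{enumerate}
\item $M$ has torsion-free homology and is tangentially homotopy equivalent to a closed manifold with a free circle action.
\item $M$ has the cohomology ring of $\mb{CP}^a\times S^{2a+1}$, and its stable tangent bundle is pulled back from $\mb{CP}^\infty$ by a generator of $H^2(M;\mb Z)$.
\end{enumerate}
\end{theorem}

In outline, our strategy resembles that of Shen's work \cite{S} on manifolds with the cohomology ring of $\mb{CP}^3\times S^7$; see also \cite{SS}. There a curvature property is passed from model manifolds to general ones in two steps. Modified surgery \cite{Kr} reduces the question to a class in a bordism group twisted over $\mb{CP}^\infty$. The filtration of this class is then controlled one prime at a time, by a factorization chosen for that prime. We also combine surgery with a prime-by-prime bordism argument. Our models are unions of circle bundles around a normal crossing divisor, and our filtration is the Adams filtration.

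Several other ideas have earlier sources. Thom spectra over products of projective spaces are known to behave like $\mm{MU}$; compare Segal \cite{Se} and Baker and Richter \cite{BR}. Surgery one stratum at a time goes back to Browder and Quinn \cite{BrQ}, and our use of it resembles the taut submanifolds of Thomas and Wood \cite{TW}. Connected sums of $T$-structures are due to Soma \cite{So} and Gromov \cite{G}. Paternain and Petean \cite{PP} performed surgery on spheres that are suitably transverse to a $T$-structure. We need surgery on \emph{arbitrary} $k$-spheres in dimension $2k+1$, with a polarized result (Proposition \ref{middle}). The question for all simply connected manifolds of odd dimension is not settled here.

Section \ref{prelim} collects the facts on $T$-structures and divisors. In Section \ref{normal}, we introduce normal structures whose bordisms carry divisors, and in Section \ref{filtration} we study their Thom spectra. Sections \ref{strata} and \ref{mid} contain the surgery. The three theorems are proved in Section \ref{proofs}.

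\section{Preliminary}\label{prelim}

For a finite set $I$, write $T^I=(S^1)^I$.

\begin{definition}\label{defT}
A \emph{polarized $T$-structure} on a closed manifold is a finite cover by open sets $U_\alpha$, called \emph{pieces}, each with a smooth circle action without fixed points, such that:
\begin{enumerate}
\item each $U_\alpha\cap U_\beta$ is invariant under both actions, and they commute there;
\item for every set $I$ of indices, the orbits of the resulting $T^I$-action on $\bigcap_{\alpha\in I}U_\alpha$ have locally constant dimension.
\end{enumerate}
\end{definition}

This is a special case of a polarized $F$-structure of positive rank \cite{CG}: only circles occur, and no finite coverings are needed.

\begin{theorem}[{Cheeger--Gromov \cite[Theorem 3.1]{CG}; see also \cite{PP}}]\label{CGthm}
A closed manifold with a polarized $T$-structure has a family of metrics with uniformly bounded sectional curvature and volume tending to $0$. Thus its minimal volume is $0$.
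\end{theorem}

The next lemma is a variant of the connected sum construction of Soma and Gromov.

\begin{lemma}\label{block}
Let $N^{2k+1}$ have a polarized $T$-structure. Suppose that a piece $U$ contains $P=S^1\times S^k\times D^k$, that its circle rotates the first factor of $P$, and that $P$ meets no other piece. Perform surgery on $\{1\}\times S^k\times\{0\}$ with the product framing. Then the new manifold has a polarized $T$-structure, unchanged outside $P$.
\end{lemma}

\begin{proof}
Write each of $\mb R^{k+1}\supset S^k$ and $\mb R^k\supset D^k$ as $\mb C^j$ or $\mb C^j\oplus\mb R$. Complex multiplication on both defines a semifree circle action $\sigma$ on $P$, trivial on the factor $S^1$. The surgery removes $S^k\times B$, where $B\subset S^1\times D^k$ is a small invariant ball around $(1,0)$, and inserts $D^{k+1}\times\partial B$. So $\sigma$ extends linearly to the resulting manifold $P'$.

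Let $\Gamma$ be its fixed set. If $k$ is odd, $\Gamma$ is a great circle in $\{0\}\times\partial B$. If $k$ is even, $\Gamma$ is obtained from $S^1\times S^0\times\{0\}$ by a $0$-surgery. In both cases $\Gamma$ is a closed $1$-manifold in the interior of $P'$. Its normal bundle is complex, hence trivial. So $\Gamma$ has a thin open tubular neighborhood $\Gamma\times\mathring D^{2k}$ on which $\sigma$ is complex multiplication on the disc. Let $\tau$ be the action on it that rotates $\Gamma$.

Replace $U$ by three pieces: $U\setminus(S^1\times S^k\times\frac12D^k)$ with the old action, $\mm{int}\,P'\setminus\Gamma$ with $\sigma$, and $\Gamma\times\mathring D^{2k}$ with $\tau$. The first and third are disjoint. Each of the other two intersections is invariant and carries a free $T^2$-action.
\end{proof}

\begin{definition}
A \emph{divisor} in a compact manifold $W$ is a finite family $D=(D_i)$ of closed, co-oriented, mutually transverse submanifolds of codimension $2$ in the interior of $W$. We also write $D$ for their union. The \emph{depth} of $D$ is the largest number of the $D_i$ through one point.
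\end{definition}

We always choose compatible tubular neighborhoods $\mc V_i$. Thus $\mc V_i$ is an open disc bundle of radius $3$ over $D_i$, and $\bigcap_{j\in J}\mc V_j$ is the fibre product of these disc bundles over $\bigcap_{j\in J}D_j$. Let $r_i$ be the radius on $\mc V_i$, extended by $3$ outside. The rotations of the $\mc V_i$ commute and preserve every $r_j$. Put
\begin{equation}\label{defZF}
\begin{split}
Z_J&=\{r_j=0 \text{ for } j\in J,\ r_i\ge 1\text{ for } i\notin J\},\\
F_J&=\{r_j=1 \text{ for } j\in J,\ r_i\ge 1\text{ for } i\notin J\}\qquad (J\ne\emptyset).
\end{split}
\end{equation}
Then $F_J=\bigcap_{j\in J}F_{\{j\}}$ is a principal $T^J$-bundle over $Z_J$. With $F=\bigcup_jF_{\{j\}}$, we have $\partial Z_\emptyset=\partial W\sqcup F$.

We round the corners of $F$ as follows. Take a smooth function $\chi:[0,3]\to[0,2]$ with $\chi=2$ near $0$, $\chi(1)=1$, $\chi=0$ on $[2,3]$, and $\chi'<0$ wherever $0<\chi<2$. Set $t_i=\chi(r_i)$ and
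$$N=\Big\{\sum\nolimits_i t_i=1\Big\}.$$
We call the closed hypersurface $N$ the \emph{link} of $D$. A radial push gives a homeomorphism of pairs $(Z_\emptyset,F)\cong(\{\sum t_i\le1\},N)$.

On $N$, let $t=(t_i)$ and define
$$O_i=\{t_i>0\},\qquad N_i=\{t_i=\max\nolimits_j t_j\},\qquad U_i(\varepsilon)=\{t_i>\max\nolimits_j t_j-\varepsilon\}.$$
A subscript $I$ denotes the intersection over $i\in I$. Let $s_I:N\to\mb R^{|I|-1}$ record the differences $t_i-t_j$ for $i,j\in I$. The following facts are immediate from the definitions.
\begin{enumerate}
\item[(N1)] The rotation of $\mc V_i$ restricts to a circle action on $O_i$ that preserves $t$. Its generating vector field is denoted by $\vartheta_i$. The torus $T^I$ acts freely on $O_I$.
\item[(N2)] The map $s_I$ is a submersion on $O_I$.
\item[(N3)] For small $\varepsilon>0$, the sets $U_i(\varepsilon)\subset O_i$ form a polarized $T$-structure on $N$. As $\varepsilon\to0$, the set $U_I(\varepsilon)$ shrinks to $N_I$.
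\end{enumerate}
Thus $N_I$ is a manifold with corners of codimension $|I|-1$. Its interior $N_I^\circ$ consists of the points that lie in no $N_j$ with $j\notin I$. Near such a point, and for small $\varepsilon$, membership in each $U_i(\varepsilon)$ depends only on $s_I$.

\section{The normal $B_m$-structure}\label{normal}

Let $\mc H$ be the Hopf bundle over $\mb{CP}^\infty$, and let $Q=\mb{CP}^\infty\wedge\mb{CP}^\infty$. Consider the stable complex bundles
$$\lambda=\mc H-1\ \text{ over }\mb{CP}^\infty,\qquad \mu=(\mc H-1)\otimes(\mc H-1)\ \text{ over }Q,$$
both trivialized at the base point. Over $B_m=X\times\mb{CP}^1\times Q^m$ we take the bundle $\xi\times\lambda\times\mu^{\times m}$. Its Thom spectrum is $\mm M\xi\wedge Y_m$, where
$$Y_m=\mm M(\lambda|_{\mb{CP}^1})\wedge(\mm M\mu)^{\wedge m}.$$
The base points give maps $S^0\to Y_0\to Y_1\to\cdots$. Denote the homotopy colimit by $Y$.

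\begin{proposition}\label{divisor}
Let $n=2k+1\ge9$. Let $M$, $M_0$ be closed $n$-manifolds with normal maps to $(X,\xi)$, where $M_0$ is empty or has a free circle action. Suppose that $[M]$ and $[M_0]$ agree in $\pi_n(\mm M\xi\wedge Y_m)$. Then there exist
\begin{enumerate}
\item a compact manifold $W$ with $\partial W=M$, and a divisor $D$ in $W$ of depth at most $k-2$;
\item a map $g:W\to\mb{CP}^1$ that sends $M$ to the base point;
\item a map $f:W\setminus D\to X$ and an isomorphism $\nu_W\cong f^\ast\xi+g^\ast\lambda$ over $W\setminus D$, which extend the normal map of $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Pontryagin--Thom construction gives a bordism $W_0$ from $M$ to $M_0$, a map $(f,g,h_1,\dots,h_m):W_0\to B_m$, and an isomorphism
$$\nu_{W_0}\cong f^\ast\xi+g^\ast\lambda+\sum\nolimits_ih_i^\ast\mu.$$
On the boundary, $g$ and the $h_i$ are constant, and these data are the given normal maps.

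The space $Q$ is the Thom space of the complex plane bundle $\mc H\times\mc H$. By transversality, we may assume that the preimages $C_i$ of its zero section under the $h_i$ are closed, mutually transverse submanifolds of codimension $4$, with complex normal bundles and compatible tubular neighborhoods. At most $\lfloor (k+1)/2\rfloor$ of them pass through one point, and this number is at most $k-2$ because $k\ge4$. The complement of the zero section in $Q$ contracts to the base point. Hence the trivialization of $h_i^\ast\mu$ on $\partial W_0$ extends over $W_0\setminus C_i$.

Now replace every normal fibre $\mb C^2$ of every $C_i$ by its blow-up at the origin. Near a point on exactly $d$ of the $C_i$, this replaces $\mb R^{n+1-4d}\times(\mb C^2)^d$ by $\mb R^{n+1-4d}\times(\mm{Bl}_0\,\mb C^2)^d$. So we obtain a smooth manifold in which the exceptional sets form a divisor of depth at most $k-2$. Its complement is $W_0\setminus\bigcup C_i$, and we compose $g$ with the blow-down map.

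Finally, attach to $M_0$ the disc bundle of the circle bundle $M_0\to M_0/S^1$. Add its zero section to the divisor; it is disjoint from the other members. Extend $g$ as a constant. The disc bundle minus its zero section is a collar on $M_0$, so $f$ and the bundle isomorphism extend over it.
\end{proof}

\section{The filtrations of $\pi_\ast(Y_m)$}\label{filtration}

The aim of this section is the following proposition.

\begin{proposition}\label{even}
$\pi_j(Y)=0$ for every odd $j$.
\end{proposition}

Fix a prime $p$. In this section, homology and cohomology have coefficients in $\mb F_p$. Let $\mc A$ be the Steenrod algebra and $\mc P$ its quotient by the two-sided ideal generated by the Bockstein. We use the following facts from \cite{Mi}. We have $\mc P=\mc A\otimes_{\mc E}\mb F_p$, where $\mc E$ is the exterior algebra on the Milnor primitives of odd degree. The dual of $\mc P$ is
$$\mc P_\ast=\mb F_p[\zeta_1,\zeta_2,\dots],\qquad \deg\zeta_i=2(p^i-1).$$
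The primitive element $\mc P^{\Delta_i}\in\mc P$ dual to $\zeta_i$ sends the first Chern class $x$ of a line bundle to $x^{p^i}$.

All our Thom spectra have cells only in even dimensions, so their cohomology groups are $\mc P$-modules. We denote Thom classes by $U$. Put
$$L=\begin{cases}Y_0& p=2,\\ S^0& p\text{ odd},\end{cases}\qquad L_q=L\wedge(\mm M\mu)^{\wedge q}.$$

\begin{lemma}\label{inject}
For every $b$, the map $\mc P\to H^\ast(L_q)$, $a\mapsto aU$, is injective in degrees at most $b$ when $q$ is large.
\end{lemma}

\begin{proof}
We show that the dual map $H_\ast(L_q)\to\mc P_\ast$ is onto in these degrees. Let $R\subset\mc P_\ast$ be the subalgebra generated by the image of $H_\ast(\mm M\mu)$. By the Cartan formula, it suffices to show that the image of $H_\ast(L)$ generates $\mc P_\ast$ as an $R$-module.

Let $x,y$ be the generators of $H^2$ of the two factors of $Q$, and let $j=p^i-1$. Since $\mc P^{\Delta_i}$ is a derivation, in $H^\ast(\mm M\mu)$ we have
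$$\mc P^{\Delta_i}U=\big((x+y)^j-x^j-y^j\big)U.$$
If $j\ge2$, the coefficient of $x^{j-1}y$ is $j\not\equiv0\pmod p$. Hence $R$ contains an indecomposable element in the degree of $\zeta_i$. For odd $p$, this gives $R=\mc P_\ast$.

For $p=2$, it gives $R[\zeta_1]=\mc P_\ast$. Moreover, $\mm{Sq}^4U=xyU\neq0$, so $\zeta_1^2\in R$. Therefore $\mc P_\ast=R+R\zeta_1$. Since $\mm{Sq}^2U\ne0$ in $H^\ast(Y_0)$, both $1$ and $\zeta_1$ lie in the image of $H_\ast(L)$.
\end{proof}

\begin{lemma}\label{factor}
For every $b\ge2$ and all large $q$, the restriction $H^\ast(L_q)\to H^\ast(L)$ factors, as a map of $\mc A$-modules, through $\mc P/\mc P^{>b}$.
\end{lemma}

\begin{proof}
Choose a finite-dimensional Hopf subalgebra $\mc P'\subset\mc P$ that contains all elements of degree at most $b$. By Lemma \ref{inject}, $\mc P'\to H^\ast(L_q)$ is injective for large $q$. A finite-dimensional Hopf algebra is self-injective, so this map has a graded $\mc P'$-linear retraction. Compose the retraction with $\mc P'\to\mc P/\mc P^{>b}$. The composite is $\mc P$-linear, since for an operation of degree greater than $b$ both sides of the required identity vanish.

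Now follow it by $\mc P/\mc P^{>b}\to H^\ast(L)$, $a\mapsto aU$. The result sends $U$ to $U$. In the degrees where $H^\ast(L)\ne0$, the module $H^\ast(L_q)$ is generated by $U$, because $Q$ is $3$-connected. So the result is the restriction map.
\end{proof}

\begin{lemma}\label{raise}
Let $j$ be odd and let $\alpha\in\pi_j(Y_m)$ have mod $p$ Adams filtration at least $s$. For large $q$, its image in $\pi_j(Y_{m+q})$ has Adams filtration at least $s+1$.
\end{lemma}

\begin{proof}
Write $Y_m=L\wedge G$, where $G$ has only even cells. Then $Y_{m+q}=L_q\wedge G$. Apply Lemma \ref{factor} with $b>s+j$. The map of Adams $E_2$-terms in bidegree $(s,s+j)$ factors through
$$\Ext_{\mc A}^{s,s+j}\big(\mc P/\mc P^{>b}\otimes H^\ast(G),\mb F_p\big)\cong\Ext_{\mc A}^{s,s+j}\big(\mc P\otimes H^\ast(G),\mb F_p\big).$$
By change of rings, this is $\Ext_{\mc E}^{s,s+j}(H^\ast(G),\mb F_p)$. The $\mc E$-module $H^\ast(G)$ is trivial and lies in even degrees, and $\Ext_{\mc E}(\mb F_p,\mb F_p)$ is polynomial on classes in even stems. Hence the group is zero.
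\end{proof}

\begin{proof}[Proof of Proposition \ref{even}]
Let $\alpha\in\pi_j(Y_m)$ with $j$ odd. This group is finite, since $Y_m$ has finite type and only even cells. By \cite{Ad}, $\Ext_{\mc A}^{s,t}(\mb F_p,\mb F_p)=0$ for $0<t-s<s$. Filtering by degree, we get
$$\Ext_{\mc A}^{s,s+j}(H^\ast(Y_{m'}),\mb F_p)=0\qquad\text{for all } s>j \text{ and all } m'.$$
So an element of $\pi_j(Y_{m'})$ of mod $p$ Adams filtration greater than $j$ has order prime to $p$. After $j+1$ applications of Lemma \ref{raise}, the $p$-primary part of $\alpha$ therefore becomes zero. We repeat this for each prime dividing the order of $\alpha$.
\end{proof}

\begin{corollary}\label{MU}
If $\alpha\in\pi_n(\mm M\xi)$ maps to zero in $\mm{MU}_n(\mm M\xi)$, then it maps to zero in $\pi_n(\mm M\xi\wedge Y_m)$ for some $m$.
\end{corollary}

\begin{proof}
The spectrum $\mm{MU}$ is built from $S^0$ by attaching cells of even dimension. By Proposition \ref{even}, the map $S^0\to Y$ extends over $\mm{MU}$. Hence $\alpha$ vanishes in $\pi_n(\mm M\xi\wedge Y)=\mm{colim}_m\,\pi_n(\mm M\xi\wedge Y_m)$.
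\end{proof}

\section{Surgery on the strata}\label{strata}

\begin{proposition}\label{lefschetz}
Let $M^{2k+1}$ and $(W,D,f,g)$ be as in Proposition \ref{divisor}. Assume that $X$ is a simply connected CW complex of finite type and that $M\to X$ is $k$-connected. Then $M$ is obtained from the link of a divisor of depth at most $k-1$ by surgery on disjoint framed $k$-spheres.
\end{proposition}

\begin{proof}
Step (1): We construct a target with one more member in its divisor.

Let $\mc X$ be obtained from $W$ by attaching the mapping cylinder of $f$ along $W\setminus\bigcup\mc V_i$. By Proposition \ref{divisor} (3), the bundles $\nu_W-g^\ast\lambda$ on $W$ and $\xi$ on $X$ glue to a bundle $\tilde\xi$ on $\mc X$. Fix $c>k+1$, and set
$$\mc T=\mc X\times\mb{CP}^c.$$
The inclusion $W\subset\mc X$ and the map $g$ give a normal map from $W$ to $(\mc T,\tilde\xi\times\lambda)$.

Let $H\subset\mb{CP}^c$ be a hyperplane, with a tubular neighborhood that misses the base point. The subspaces $D_i\times\mb{CP}^c$ and $\mc X\times H$ of $\mc T$ have compatible disc bundle neighborhoods, and at most $k-1$ of them meet. Define $Z_J(\mc T)$, $F_J(\mc T)$ and $F(\mc T)$ by \eqref{defZF}. The complement of an open tube around $H$ is a disc, so
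$$\big(Z_\emptyset(\mc T),F(\mc T)\big)=\big(Z_\emptyset(\mc X),F(\mc X)\big)\times(D^{2c},S^{2c-1}).$$
Hence this pair is $(2c-1)$-connected, and $Z_\emptyset(\mc T)\simeq X$.

Consider normal maps $W'\to\mc T$ that restrict to the given one on $\partial W'=M$, are transverse to all intersections of these subspaces, and are bundle maps over their disc bundle neighborhoods. Our map from $W$ is of this kind after a homotopy. For any such map, the preimages form a divisor in $W'$ of depth at most $k-1$. We get maps
\begin{equation}\label{stratummap}
Z_J(W')\to Z_J(\mc T),\qquad \dim Z_J(W')=2(k+1-|J|).
\end{equation}
They are normal maps, since the normal bundle of $Z_J(W')$ in $W'$ is pulled back from $Z_J(\mc T)$.

Step (2): We make each map \eqref{stratummap} $(k+1-|J|)$-connected.

A normal map from a compact $2q$-manifold to a complex of finite type can be made $q$-connected by finitely many surgeries in the interior \cite[Theorem 1.2]{W}. Here adding a sphere as a new component counts as a surgery.

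The trace of a surgery on \eqref{stratummap} is given by a handle mapping to $Z_J(\mc T)$. Pull back to this handle the polydisc bundle of $Z_J(\mc T)$ in $\mc T$. The total space is a handle that we attach to $W'\times[0,1]$, and the map to $\mc T$ and the bundle isomorphism extend over it. This is a surgery on $W'$ which induces the given one on $Z_J(W')$. It changes $Z_{J'}(W')$ only if $J'\subset J$. We can therefore treat the sets $J$ in order of decreasing size, ending with $J=\emptyset$.

Step (3): We examine the bordism $Z=Z_\emptyset(W')$ from the link $N\cong F(W')$ to $M$.

The bundle $F_J(W')$ is pulled back from $F_J(\mc T)$. So $F_J(W')\to F_J(\mc T)$ is $(k+1-|J|)$-connected for all $J\neq\emptyset$. A map of homotopy pushouts is $q$-connected if it is $q$-connected on the two parts and $(q-1)$-connected on their intersection \cite[Theorem 6.7.9]{tD}. By induction on the number of faces, $F(W')\to F(\mc T)$ is $k$-connected.

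Thus $N\to X$ and $M\to X$ are $k$-connected, while $Z\to X$ is $(k+1)$-connected. Hence $N$, $M$, $Z$ are simply connected, and the pairs $(Z,N)$ and $(Z,M)$ are $k$-connected. By Poincar\'e--Lefschetz duality, $H_\ast(Z,N;\mb Z)$ is free and concentrated in degree $k+1$. As $\dim Z\ge6$, Smale's theorem on minimal handle decompositions \cite{Sm} shows that $Z$ is built from $N\times[0,1]$ with handles of index $k+1$ only.
\end{proof}

\section{Surgery in the middle dimension}\label{mid}

\begin{proposition}\label{middle}
Let $N^{2k+1}$ be the link of a divisor of depth at most $k-1$. Every manifold obtained from $N$ by surgery on disjoint framed $k$-spheres admits a polarized $T$-structure.
\end{proposition}

Let $S\subset N$ be the union of the spheres, with normal framing
$$(u_1,\dots,u_{k-1},e_1,e_2).$$
We may change $S$ by an isotopy and the framing by a homotopy. The plan is to add the rotation of the $(e_1,e_2)$-plane to the $T$-structure (N3). We then delete all other actions near a parallel copy of $S$, so that Lemma \ref{block} applies.

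Call two distinct points $a,b\in S$ a \emph{double pair} if $a\in N_I$ and $b\in T^Ia$ for some $I$. Whenever $N_I\ne\emptyset$, we write
$$d=|I|\le k-1,\qquad l=k+1-d\ge2.$$

\begin{lemma}\label{position}
We can arrange the following.
\begin{enumerate}
\item $S$ is transverse to every $N_I$.
\item Along $S\cap N_I$, the vectors $\vartheta_i$ $(i\in I)$, $e_1$, $e_2$ are linearly independent modulo $TS$.
\item There are finitely many double pairs, and they are disjoint.
\item Each double pair $a,b\in N_I^\circ$ lies in a $T^I$-equivariant chart with coordinates $(\theta,s,x,y)\in T^I\times\mb R^{d-1}\times\mb R^l\times\mb R^l$, defined for small $(s,x,y)$, where $s=s_I$. In this chart, $S$ consists of the two sheets
$$\{\theta=\theta_a(s),\ y=0\}\qquad\text{and}\qquad\{\theta=\theta_b(s),\ x=0\},$$
and $a$, $b$ are their points with $(s,x,y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
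Item (1) holds after a small isotopy. Then $S\cap N_I$ has dimension $l$, and $N_I$ is a principal $T^I$-bundle over a manifold of dimension $2l$. The normal bundle of $S\cap N_I$ in $N_I$ is the restriction of that of $S$ in $N$.

For (2), choose constant linear combinations $v_i$ of $u_1,\dots,u_{k-1}$, one for each index $i$, such that any $k-1$ or fewer of them are independent. It suffices to arrange that $v_i=\vartheta_i$ modulo $TS$ along $S\cap N_i$.

We use the multi-compression theorem of Rourke and Sanderson \cite[Section 4]{RS}. Suppose that a compact $l$-dimensional submanifold of $V^q\times\mb R^d$ has $d$ independent normal vector fields, and that $q>l$. Then a $C^0$-small isotopy of the submanifold and the fields turns them into the coordinate fields of $\mb R^d$. The isotopy can be taken fixed on a closed set near which this already holds. Being local and relative, the theorem applies chart by chart in a principal torus bundle.

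We treat the sets $I$ in order of decreasing size. By induction, $v_i=\vartheta_i$ for $i\in I$ on the boundary of $S\cap N_I$. After a small homotopy of the framing, this also holds near the boundary. The theorem gives an isotopy with compact support in $N_I^\circ$ that achieves it on all of $S\cap N_I$. The deformation of the $v_i$ extends to one of the whole framing. By (N2), the isotopy extends to an isotopy of $N$ that preserves $s_I$ and is supported away from the $N_j$ with $j\notin I$. So (1) and the earlier steps are not disturbed. This proves (2).

Conditions (1) and (2) are open, so we may now put $S$ in general position by the multijet transversality theorem. For $J\subset I$, the pairs $(z,\theta z)$ with $z\in N_I^\circ$ and $\theta\in T^J$ form a submanifold of $N\times N$ of codimension $2k+|I|-|J|$. Pairs of distinct points of $S$ therefore miss it if $J\ne I$, and meet it transversally in isolated points if $J=I$. The first assertion prevents double pairs from accumulating at a deeper stratum, and (2) prevents them from accumulating at the diagonal. So there are finitely many. Triples in one $T^I$-orbit of $N_I^\circ$ have codimension $4k+1-d>3k$ in $N^3$, so distinct points of $S$ form no such triple. This proves (3).

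By (2) and transversality, the branches of $S$ at $a$ and $b$ project to transverse submanifolds of $O_I/T^I$, and $s_I$ is a local coordinate system on their intersection. So there are coordinates $(s,x,y)$ on the quotient in which they are $\{y=0\}$ and $\{x=0\}$. In a local trivialization, the branches are graphs $\theta=\theta_a(s,x)$ and $\theta=\theta_b(s,y)$. Multiplying the coordinate $\theta$ by
$$\theta_a(s,0)\,\theta_a(s,x)^{-1}\,\theta_b(s,0)\,\theta_b(s,y)^{-1}$$
gives (4).
\end{proof}

\begin{lemma}\label{tube}
There is a tubular neighborhood $\varphi:S\times D^{k-1}\times D^2\to N$, with discs of small radius and coordinates $(z,u,w)$, that represents the framing up to homotopy and has the following properties.
\begin{enumerate}
\item Near $S\cap N_i$, the field $\vartheta_i$ has no $w$-component and is independent of $w$. Near $S\cap N_I$, the function $s_I$ is independent of $w$.
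\item Near the points $a$ and $b$ of a double pair, $\varphi$ is given respectively by
\begin{align*}
((s,x),u,w)&\mapsto\big(\theta_a(s)\exp u',\ s,\ x,\ (w,u'')\big),\\
((s,y),u,w)&\mapsto\big(\theta_b(s)\exp u',\ s,\ (w,u''),\ y\big).
\end{align*}
Here $u=(u',u'')\in\mb R^d\times\mb R^{l-2}$, after an orthogonal change of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{position} (2), after linear changes of $x,y$ and a homotopy of the framing preserving that condition, we have $e_j=\partial/\partial y_j$ near $a$ and $e_j=\partial/\partial x_j$ near $b$, for $j=1,2$.

We use two observations. First, near $S\cap N_I$, the manifold $S$ lies in a submanifold of codimension $d$ transverse to the $T^I$-orbits. A function or vector field prescribed along this slice extends uniquely to a germ invariant under the fields $\vartheta_i$, $i\in I$.

Second, there is a partition of unity $(\psi_I)$ on $N$, consisting of functions of $t$, such that $\psi_I$ is supported arbitrarily close to $N_I$ and vanishes near $N_j$ for $j\notin I$. The $\psi_I$ are invariant under all the actions. Near $N_J$, only the $\psi_I$ with $I\supset J$ are nonzero.

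For each $I$, choose near $S\cap N_I$ a map $h_I$ to $\mb R^2$ that is invariant under the $\vartheta_i$ with $i\in I$, vanishes on $S$, and whose differential sends $e_1,e_2$ to the standard basis. Take $h_I=(y_1,y_2)$ near $a$ and $h_I=(x_1,x_2)$ near $b$. Then $h=\sum\psi_Ih_I$ is a submersion near $S$, and $\vartheta_ih=0$ near $S\cap N_i$.

The map $(h,s_I)$ is a submersion near $S\cap N_I$, because $h|_S=0$ and $s_I|_S$ is a submersion there. Choose invariant vector fields near $S\cap N_I$ that annihilate $s_I$ and lift the coordinate fields of $\mb R^2$ under $h$. Near $a$ and $b$, take $\partial/\partial y_j$ and $\partial/\partial x_j$. Patch them with a finer partition of unity of the same kind. We obtain lifts $\eta_1,\eta_2$ near $S$ that commute with $\vartheta_i$ near $S\cap N_i$ and annihilate $s_I$ near $S\cap N_I$.

Finally, choose a tubular neighborhood $S\times D^{k-1}$ of $S$ in $h^{-1}(0)$. We take it to represent $(u_1,\dots,u_{k-1})$ modulo $e_1,e_2$, up to homotopy, and to be given by (2) with $w=0$ near the double pairs. Let $\varphi(z,u,w)$ be the image of $(z,u)$ under the time-one flow of $w_1\eta_1+w_2\eta_2$. Both properties follow.
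\end{proof}

\begin{proof}[Proof of Proposition \ref{middle}]
Let $\rho$ be the circle action on the image of $\varphi$ that rotates $w$. For small $\varepsilon>0$, define $\rho$-invariant sets $P\subset K\subset\Omega$ by
\begin{align*}
\Omega&=\{|u|<3\varepsilon,\ \varepsilon<|w|<7\varepsilon\},\\
K&=\{|u|\le2\varepsilon,\ 2\varepsilon\le|w|\le6\varepsilon\},\\
P&=\{|u|\le\varepsilon,\ 3\varepsilon\le|w|\le5\varepsilon\}.
\end{align*}
Put $U_i=U_i(\varepsilon)$, $U_i^+=U_i(2\varepsilon)$ and $\bar U_i=\{t_i\ge\max_jt_j-\varepsilon\}$. By Lemma \ref{tube} (1), $\rho$ preserves the intersections of these sets with $\Omega$.

Suppose that $z\in\Omega\cap U_I^+$, $\theta\in T^I$ and $\theta z\in\Omega$. If $\varepsilon$ is small enough, one of the following holds.
\begin{enumerate}
\item[(A)] The element $\theta$ is close to $1$. In this case $\theta\rho_\gamma(z)=\rho_\gamma(\theta z)$ for all $\gamma\in S^1$, by Lemma \ref{tube} (1).
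\item[(B)] The points $z$ and $\theta z$ are close to the two points of a double pair.
\end{enumerate}
Indeed, as $\varepsilon\to0$, any limit of such data satisfies $z\in S\cap N_I$ and $\theta z\in S$, and $T^I$ acts freely on $N_I$.

Step (1): We extend $\rho$ along the old orbits.

Order each double pair as $(a,b)$. Let $S_1\subset S$ be a union of small coordinate balls around the points $a$, and $S_2$ a union of such balls around the points $b$. We choose them with disjoint closures and so that Lemma \ref{tube} (2) holds over them. Let $S_0$ be the complement of smaller closed balls. These sets are fixed before $\varepsilon$. For $\nu=0,1,2$, let $\Omega_\nu$ be the part of $\Omega$ over $S_\nu$, and define the open set
$$E_\nu=\bigcup\nolimits_IT^I\cdot(\Omega_\nu\cap U_I^+).$$

The closure of $S_\nu$ does not contain both points of a double pair, so only (A) occurs within $\Omega_\nu$. Hence the formula $\rho^\nu_\gamma(\theta z)=\theta\rho_\gamma(z)$ defines a free smooth circle action $\rho^\nu$ on $E_\nu$. Since the tori preserve $t$, the set $E_\nu\cap U_i$ is invariant under the $i$-th circle. It is also invariant under $\rho^\nu$, and the two actions commute. On $E_\nu\cap U_I$, the generator of $\rho^\nu$ and the $\vartheta_i$, $i\in I$, are independent, by Lemma \ref{tube} (1).

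Between $\Omega_0$ and $\Omega_\nu$, again only (A) occurs. So $E_0\cap E_\nu$ is invariant, and $\rho^0=\rho^\nu$ there. The set $E_1\cap E_2$ lies in the charts of the double pairs. In such a chart, $\rho^1$ rotates $(y_1,y_2)$ and $\rho^2$ rotates $(x_1,x_2)$. Membership in $E_1$ depends only on $(\theta,s,|x|,y)$, and membership in $E_2$ only on $(\theta,s,x,|y|)$. So $E_1\cap E_2$ is invariant under both actions. They commute, and their generators and the $\vartheta_i$ are independent.

Step (2): We delete the other actions near $P$.

Consider the compact set
$$C=\bigcup\nolimits_IT^I\cdot(K\cap\bar U_I),\qquad K\subset C\subset E_0\cup E_1\cup E_2.$$
As before, $C\cap U_i$ is invariant under the $i$-th circle.

We claim that $\rho^\nu$ preserves the intersections of $E_\nu$ with $C$, with $\mm{int}\,K$ and with $P$. A point of one of these intersections is a torus translate both of a point $z\in\Omega_\nu$ and of a point $z'\in K$. For the last two sets we take $z'$ to be the point itself. If $z,z'$ are related as in (A), then $\rho^\nu$ acts by applying $\rho$ to $z'$, and the claim is clear. In case (B), say $z$ is near $a$ and $z'$ is near $b$. Then $\rho^\nu$ rotates $(y_1,y_2)$. Near $b$, the sets $K$, $P$ and $\bar U_I$ are defined by conditions on $(\theta,s,x)$ alone, and the claim follows.

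The same two cases show that $E_\nu\cap\mm{int}\,K$ is invariant under $\rho$. They divide this set into two open parts. On the first, $\rho=\rho^\nu$. On the second, $\rho$ and $\rho^\nu$ are commuting independent rotations.

Consequently, the open sets
$$U_i\setminus C,\qquad E_\nu\setminus P\ \ (\nu=0,1,2),\qquad \mm{int}\,K,$$
with the $i$-th circle, $\rho^\nu$ and $\rho$ respectively, cover $N$ and satisfy Definition \ref{defT} (1). Consider the pieces that contain a given point. Near that point, their generating fields are linearly independent once equal ones are identified. So Definition \ref{defT} (2) holds as well.

Step (3): The set $P\cong S^1\times S\times D^{k-1}\times[3\varepsilon,5\varepsilon]$ meets only the piece $\mm{int}\,K$, whose circle rotates the first factor. For $|w_0|=4\varepsilon$, the parallel copy $\varphi(S\times\{0\}\times\{w_0\})$ with its product framing gives the same surgery as $S$. Applying Lemma \ref{block} to each of its components completes the proof.
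\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{criterion} and \ref{appl}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Corollary \ref{MU}, $[M]$ and $[M_0]$ agree in $\pi_n(\mm M\xi\wedge Y_m)$ for some $m$. By Propositions \ref{divisor} and \ref{lefschetz}, $M$ is obtained from the link of a divisor of depth at most $k-1$ by surgery on disjoint framed $k$-spheres. Proposition \ref{middle} gives a polarized $T$-structure on $M$, and Theorem \ref{CGthm} gives $\MinVol(M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n=1,3,5$, the sphere $\Sigma$ is standard, by Perelman's theorem for $n=3$ and by \cite{KM} for $n=5$. So it carries the Hopf action. For $n=7$, it is a Brieskorn sphere $\Sigma(2,2,2,3,6j-1)$ \cite{Br}, whose weighted circle action has no fixed points. In these cases a single piece is a polarized $T$-structure.

Let $n\ge9$ be odd. By \cite[Theorem 3.1]{KM}, $\Sigma$ is stably parallelizable, so it has a normal map to a point. This map is $k$-connected, and $\mm{MU}_n=0$ by \cite{Mi}. Theorem \ref{criterion} with $M_0=\emptyset$ proves (1).

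For odd $n$, item (2) follows from (1) and Theorem \ref{CGthm}. For even $n$, the Euler characteristic of $\Sigma$ is $2$, so the Chern--Gauss--Bonnet formula gives $\MinVol(\Sigma)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{appl}]
(1) Let $f:M\to M_0$ be a tangential homotopy equivalence, where $M_0$ has a free circle action. Take $X=M_0$ and $\xi=\nu_{M_0}$. Then $f$ and the identity of $M_0$ are normal maps. After composing the bundle isomorphism with a reflection if necessary, $[M]$ and $[M_0]$ have the same image in $H_n(\mm M\xi;\mb Z)\cong\mb Z$. Hence $[M]-[M_0]$ has finite order. Since $H_\ast(\mm M\xi;\mb Z)$ is free, the Atiyah--Hirzebruch spectral sequence for $\mm{MU}_\ast(\mm M\xi)$ collapses, and this group is torsion-free. So Theorem \ref{criterion} applies.

(2) Here $k=2a$. A generator of $H^2(M;\mb Z)$ gives a $k$-connected map $f:M\to\mb{CP}^\infty$, and $\nu_M\cong f^\ast\xi$ for some $\xi$ by assumption. The spectrum $\mm M\xi$ has only even cells, so $\mm{MU}_{4a+1}(\mm M\xi)=0$. Apply Theorem \ref{criterion} with $M_0=\emptyset$.
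\end{proof}

\end{document}
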